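\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\s}{\mathbf{s}}

\title[Large multiplicity in bounded geometry]{Large multiplicity of Laplacian eigenvalues in negatively curved surfaces of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed surfaces of genus $g$, with curvature arbitrarily close to $-1$ and arbitrarily large injectivity radius, whose first positive Laplacian eigenvalue has multiplicity at least $g^{3/4-\varepsilon}$. The order $\sqrt g$ predicted by Colin de Verdière is therefore wrong by a power of $g$, even among the surfaces for which Letrouit and Machado proved a sublinear upper bound. We also construct hyperbolic surfaces of large injectivity radius with $g^{1-\varepsilon}$ eigenvalues within relative distance $\exp(-g^c)$ of the first positive one. The proofs combine polynomials over finite fields with quantitative analytic continuation of harmonic functions.
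\end{abstract}

\section{Introduction}

\subsection{Main results}
Write $0=\lambda_1(M)<\lambda_2(M)\le\dots$ for the Laplacian eigenvalues of a closed connected Riemannian surface $M$. For $b\le a<0$ and $\rho>0$, let $\mathcal M_g^{(a,b,\rho)}$ consist of such surfaces with genus $g$, curvature in $[b,a]$ and injectivity radius at least $\rho$.

Letrouit and Machado \cite{LM} proved that in this class the multiplicity of $\lambda_2$ is $O(g/\log\log g)$. Colin de Verdière \cite{CdV86} had conjectured that the maximal multiplicity, over all metrics, is asymptotic to $\sqrt{12g}$, and \cite{LM} asks which of the two orders is nearer the truth. We show that the square root is not the right order in any of these classes with $b<a$.

\begin{theorem}[Multiplicity of $\lambda_2$]\label{t:main}
Let $b<a<0$, $\rho>0$ and $\varepsilon>0$. For infinitely many $g$ there is an orientable $M\in\mathcal M_g^{(a,b,\rho)}$ such that $\lambda_2(M)$ has multiplicity at least $g^{3/4-\varepsilon}$.
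\end{theorem}

The upper bound of \cite{LM} also holds for the number of eigenvalues in a window of relative size $1/\log^\beta g$ above $\lambda_2$. Our second result shows that this count admits no power saving, even in constant curvature and for far shorter windows.

\begin{theorem}[Approximate multiplicity in constant curvature]\label{t:approx}
For all $\rho,\varepsilon>0$ there is $c>0$ such that, for infinitely many $g$, some orientable $M\in\mathcal M_g^{(-1,-1,\rho)}$ has at least $g^{1-\varepsilon}$ eigenvalues in $[\lambda_2(M),(1+e^{-g^c})\lambda_2(M)]$.
\end{theorem}

\subsection{Almost hyperbolic metrics}
Theorem \ref{t:main} follows from a more precise statement.

\begin{theorem}\label{t:precise}
Let $\rho>0$ and let $d\ge1$ be an integer. For every sufficiently large power $q$ of $2$ there are a closed connected orientable hyperbolic surface $(M,\mathsf g_0)$, of genus $g\asymp q^{4d+31}$ and injectivity radius at least $\rho$, and a smooth function $\phi$ with $\|\phi-1\|_{C^k}\le C_ke^{-q}$ for all $k$, such that $\lambda_2(M,\phi\mathsf g_0)$ has multiplicity $\binom q{3d}$. The constants do not depend on $q$.
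\end{theorem}

We do not determine the optimal exponent in Theorem \ref{t:main}, and we prove nothing about exact multiplicities in constant curvature. Our surfaces have $\lambda_2\to0$.

\subsection{Bibliographical comments}\

\medskip
\noindent\textbf{Upper bounds.} The first bound in terms of the genus is due to Cheng \cite{Cheng}. Besson \cite{Besson} made it linear, and Sévennec \cite{Sev} obtained $2g+3$ for $g\ge2$. Fortier Bourque and Petri \cite{FP} lowered this to $2g-1$ for hyperbolic surfaces of large genus. He, Wu and Zhang \cite{HWZ} extended the sublinear bound of \cite{LM} to hyperbolic surfaces with $o(g)$ short geodesics.

\medskip
\noindent\textbf{Lower bounds and the conjecture.} Multiplicities of order $\sqrt g$ were obtained by Burger and Colbois \cite{BC}, using large irreducible representations, and by Colbois and Colin de Verdière \cite{CC}, using pinched geodesics. The exact formula conjectured in \cite{CdV86} fails in genus $10$, $17$ and $37$ by the work of Fortier Bourque, Gruda-Mediavilla, Petri and Pineault \cite{FGPP}. They ask whether the bound $O(\sqrt g)$ survives, and note that a single irreducible representation cannot beat it. Theorem \ref{t:main} answers their question negatively. We know of no earlier example in a class $\mathcal M_g^{(a,b,\rho)}$ with multiplicity of larger order than $\sqrt g$. The windows in Theorem \ref{t:approx} should be compared with \cite[Proposition 1.3]{LM}, where $g-1$ eigenvalues are made arbitrarily close by letting the injectivity radius tend to $0$.

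\medskip
\noindent\textbf{Literature on graphs.} The method of \cite{LM} comes from the work of Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} on graphs of bounded degree. Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} constructed such graphs with $n$ vertices and second eigenvalue multiplicity $\sqrt{n/\log_2 n}$. For growing degree, much larger multiplicities occur in Wenger graphs, whose spectrum was computed by Cioabă, Lazebnik and Li \cite{CLL}. Our starting point is a variant of their computation.

\medskip
\noindent\textbf{Borrowed tools.} The affine group of a finite field was used for multiplicity problems in \cite{BC,HSZZ}. Removing a small error by a transversality and fixed point argument is Colin de Verdière's method \cite{CdV86,CdV88}. Lemma \ref{l:chain}(c) is Birkhoff's contraction principle \cite{Bir}, and Lemma \ref{l:cartan} is an estimate of Cartan--Remez type. For the two-constants theorem, which we use repeatedly, see \cite{Ran}.

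\subsection{Strategy of proof}

\subsubsection{Warm-up: a graph}
Let $q$ be a power of $2$ and $1\le L<q$. Let $V$ be the $\F_2$-vector space of polynomials over $\F_q$ of degree at most $L$ whose coefficient of degree $L$ lies in $\F_2$. Consider the linear forms
\begin{equation}\label{e:forms}
f\longmapsto\Tr(\theta f(\eta)),\qquad \eta\in\F_q,\ \theta\in\F_q^*,
\end{equation}
where $\Tr:\F_q\to\F_2$ is the trace. If $f$ has $k$ distinct roots in $\F_q$, exactly $\frac q2(q-k)$ of these forms equal $1$ at $f$. The Cayley graph of $V^*$ with these generators therefore has Laplacian eigenvalues $q(q-k)$, indexed by $f\in V$. The smallest positive one corresponds to the set $\mathcal S$ of monic polynomials with $L$ distinct roots. Its multiplicity is $\binom qL$, while the graph has $2q^L$ vertices and degree less than $q^2$.

\subsubsection{Main steps}
A surface modelled on this graph retains the multiplicity only approximately. In bounded geometry the errors cannot be sent to zero by pinching, so they have to be compared with the size of the available corrections.
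\begin{enumerate}[(i)]
\item We obtain $M$ by reflecting a bordered surface $P$ in its boundary circles. Each $f\in V$ then gives a mixed Dirichlet--Neumann problem on $P$.
\item The surface $P$ is a star with arms of length $R$, permuted $2$-transitively. Up to an error exponentially small in $R$, the first eigenvalue of each problem is governed by a sum of one number per arm, its \emph{response}. This gives Theorem \ref{t:approx}.
\item Take $L=3d$. To the ends of the arms we attach surfaces of area about $q^d$, on which the squares of $q^{3d}$ solutions are linearly independent with condition number about $\exp(q^d)$. Changing the conformal factor then moves the responses independently. This is the main step.
\item The attached surfaces disturb the eigenvalues by much more than they can correct. We arrange them in $L$ levels of decreasing strength, each level cancelling the disturbance created by the next. With $R$ about $q^d$, the last level also absorbs the error from (ii).
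\end{enumerate}

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{s:prelim} introduces the building blocks and step (i). Steps (ii) and (iii) occupy Section \ref{s:key}, and the theorems are proved in Section \ref{s:proofs}. Two elementary lemmas are proved in the appendix.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
Fix $\rho>0$ and $d\ge1$, and put $L=3d$. The letters $C,c$ denote positive constants that depend only on $\rho$ and $d$ and may change from line to line. Throughout, $q$ is a power of $2$, large in terms of $\rho$ and $d$, and
\[
p\text{ is a prime with }q^4\le p\le 2q^4,\qquad R=q^{20}\ \text{ or }\ R=q^{d+23}.
\]
In particular $p^4\le R\le q^C$. Gradients, integrals and $\Delta\le0$ refer to the hyperbolic metric $\mathsf g_0$. The Rayleigh quotient of $\phi\mathsf g_0$ is $\int|\nabla u|^2/\int\phi u^2$.

Let $X\subset V$ be the set of monic polynomials of degree $L$, identified with $\F_q^L$ through the coefficients $x=(x_1,\dots,x_L)$. It is an affine hyperplane not containing $0$. Hence every affine map $X\to\F_2$ extends uniquely to an element of $V^*$. On $\C^X$ we use the Euclidean norm $|\cdot|$ and the norms $|\cdot|_1$, $|\cdot|_\infty$. They agree up to factors $q^C$.

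\subsection{Cells and chains}

\begin{lemma}\label{l:cell}
There is a compact connected oriented hyperbolic surface $\Pi$, bounded by at least three geodesics of equal length, in which every closed geodesic, and every geodesic arc joining $\partial\Pi$ to itself and not contained in $\partial\Pi$, has length at least $2\rho$.
\end{lemma}

A \emph{cell} is a copy of $\Pi$. Three of its boundary circles are named the \emph{entrance}, the \emph{exit} and the \emph{side}. Cells are always glued using fixed arclength parametrizations of these circles. Boundary circles that remain unglued are \emph{holes}. A \emph{chain} is a sequence of cells, the exit of each glued to the entrance of the next.

Only finitely many local configurations occur. So trace inequalities, elliptic estimates, Harnack's inequality and Hopf's lemma hold on any bounded number of cells with uniform constants. If $Y$ is a connected union of $n$ cells and $\Pi',\Pi''$ are two of them, summing Poincaré inequalities along a path gives
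\begin{equation}\label{e:path}
\int_{\Pi'}u^2\le C\int_{\Pi''}u^2+Cn\int_Y|\nabla u|^2 .
\end{equation}
The first term on the right can be dropped if $u$ vanishes on a boundary circle of $Y$, and then $\int_Yu^2\le Cn^2\int_Y|\nabla u|^2$. These statements remain true in any finite cover of $Y$, with the same constants, if cells and circles are replaced by their full preimages. To see this, apply them to the $\ell^2$ norm of $u$ on the fibres. Finally, on a connected $m$-sheeted cover of $Y$, the same path argument gives
\begin{equation}\label{e:poinc}
\int u^2\le C(mn)^2\int|\nabla u|^2
\end{equation}
if $u$ has mean zero or vanishes on one boundary circle.

\begin{lemma}[Estimates on chains]\label{l:chain}
Consider a chain of $n\ge3$ cells with entrances $\gamma_1,\dots,\gamma_n$. Let $\gamma'$ be the exit or the side of its last cell. In \textup{(a)} and \textup{(c)}, all functions satisfy the Neumann condition on the boundary circles other than $\gamma_1$ and $\gamma'$.
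\begin{enumerate}[\upshape(a)]
\item The harmonic function equal to $1$ on $\gamma_1$ and $0$ on $\gamma'$ has flux at least $c/n$. Every superharmonic $u\ge0$ satisfies $\min_{\gamma_n}u\ge\frac cn\min_{\gamma_1}u$.
\item Let $Y_1$ be a finite cover of the chain, possibly with a further surface attached along the preimage of $\gamma'$. Let $Y_k$ be the part of $Y_1$ beyond $\gamma_k$. Let $\Delta u+\lambda\phi u=0$ on $Y_1$, with a Dirichlet or Neumann condition on each boundary circle not lying over $\gamma_1$. Suppose that $\|u\|_{L^2}\le\kappa\|\nabla u\|_{L^2}$ over each cell of the chain, with $\kappa\ge1$, and that $\lambda\int|\phi|u^2\le\frac12\int|\nabla u|^2$ on each $Y_k$. Then
$\int_{Y_n}|\nabla u|^2\le e^{-cn/\kappa}\int_{Y_1}|\nabla u|^2$.
\item Let $0\le\lambda\le c/n^2$. Let $u$ and $\psi$ solve $\Delta u+\lambda u=0$ on the chain and vanish on $\gamma'$, with $\psi=1$ on $\gamma_1$. Then there is a number $\kappa$ such that $|u-\kappa\psi|\le Ce^{-cn}(\max_{\gamma_2}|u|)\,\psi$ on the last cell.
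\end{enumerate}
\end{lemma}

\subsection{Reflection in the holes}\label{s:reflect}
Let $P$ be a connected oriented surface obtained by gluing finite covers of cells. Give each hole $\gamma$ a \emph{label} $v_\gamma\in V^*$. Assume that the labels span $V^*$ and that the label $0$ occurs. Put
\[
M=(P\times V^*\times\F_2)/\!\sim,\qquad (z,v,e)\sim(z,v+v_\gamma,e+1)\quad\text{for }z\in\gamma .
\]
This is a closed connected hyperbolic surface, oriented by reversing the orientation of the copies with $e=1$. Its area is $2|V|\operatorname{area}(P)$. Its injectivity radius is at least $\rho$, because a closed geodesic either lies in a cover of a cell or contains an arc as in Lemma \ref{l:cell}. A smooth function $\phi>0$ on $P$ that is constant near each hole defines a smooth metric $\phi\mathsf g_0$ on $M$.

Decomposing $H^1(M)$ under the characters of $V^*\times\F_2$ gives the following standard fact.

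\begin{lemma}\label{l:sectors}
The spectrum of $(M,\phi\mathsf g_0)$ is the union, over $(f,e)\in V\times\F_2$, of the spectra of $(P,\phi\mathsf g_0)$ with the Dirichlet condition on the holes where $v_\gamma(f)+e=1$ and the Neumann condition on the others.
\end{lemma}

\section{Key lemmas}\label{s:key}

\subsection{Additivity of responses}\label{s:star}
Let $W$ be a chain of $R$ cells and let $\sigma$ be the side of its last cell. Glue the exit of one more cell $\Pi_0$ to the entrance of $W$. Glue to $\sigma$ a connected union $Z$ of at most $R$ cells. The holes of $Z$ do not include $\sigma$.

Let $G$ be the affine group of $\F_p$, and $G_0$ the stabilizer of $0$, which is cyclic of order $p-1$. Collapse the handles of $\Pi_0\cup W$, and fill in all its boundary circles except the entrance and side of $\Pi_0$ and the exit of $W$. This maps $\Pi_0\cup W$ onto a pair of pants, with $W$ going to a collar of one cuff. Send that cuff to a generator of $G_0$, another cuff to a nonzero translation, and $\pi_1(Z)$ to the identity. Let $P\to\Pi_0\cup W\cup Z$ be the resulting $G$-cover, and $H\subset P$ the preimage of $\Pi_0\cup W$.

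The preimage of $\Pi_0$ is connected. The preimage of $W$ consists of $p$ \emph{arms}, which $G$ permutes $2$-transitively. Each arm is a cyclic cover of $W$ of degree $p-1$, in which the preimage of each cell is connected; we call it a \emph{ring}. The preimage $\sigma_i$ of $\sigma$ in the $i$-th arm consists of $p-1$ circles, each carrying a copy of $Z$.

A \emph{state} is a pair $s=(\D,\phi)$, where $\D$ is a set of holes of $Z$ and $\phi$ is a smooth function on $Z$ with $|\phi|\le4$. A \emph{configuration} $\s=(s_1,\dots,s_p)$ puts the state $s_i$ on all copies of $Z$ on the $i$-th arm, and puts $\phi=1$ on $H$. Admissible functions are the $H^1$ functions that vanish on the holes in the sets $\D$. When $\frac12\le\phi\le2$, we write $\mu_1(\s)\le\mu_2(\s)$ for the first two eigenvalues of the corresponding mixed problem on $(P,\phi\mathsf g_0)$.

In this section we fix a number $\lambda$ with
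\begin{equation}\label{e:lambda}
q^{-C}\le\lambda\le\frac{C}{qR^2},\qquad\text{and put}\qquad Q(u)=\int|\nabla u|^2-\lambda\phi u^2 .
\end{equation}
Let $P_i$ be the union of $H$ and the copies of $Z$ on the $i$-th arm.

\begin{lemma}\label{l:coercive}
If $u\in H^1(P_i)$ vanishes on $\sigma_j$ for all $j\ne i$, then $\int u^2\le CR^2\int|\nabla u|^2$. Consequently $Q(u)\ge cR^{-2}\|u\|_{H^1}^2$.
\end{lemma}

\begin{proof}
Let $\mathcal E=\int|\nabla u|^2$. By \eqref{e:path}, the arms $j\ne i$ together contribute at most $CR^2\mathcal E$ to $\int u^2$, and the first ring of each contributes at most $CR\mathcal E$. Let $Y$ be the union of the preimage of $\Pi_0$ and all first rings, and let $\bar u$ be the mean of $u$ on $Y$. By \eqref{e:poinc}, $\int_Y(u-\bar u)^2\le Cp^4\mathcal E\le CR\mathcal E$. A ring has area $\asymp p$, so $p\bar u^2\le CR\mathcal E$. Hence $\int_Yu^2\le CpR\mathcal E$, and the first ring of the $i$-th arm contributes at most $CR\mathcal E$. Now apply \eqref{e:path} to that arm together with its copies of $Z$.
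\end{proof}

For $f\in H^{1/2}(\sigma_i)$, let $u_f$ minimize $Q$ on $H$ among functions equal to $f$ on $\sigma_i$ and to $0$ on the other $\sigma_j$. Then $\|u_f\|_{H^1}\le q^C\|f\|$, where $\|f\|$ is the $H^{1/2}$ norm. The next lemma says that distinct arms interact through a single linear form.

\begin{lemma}\label{l:cross}
There is a smooth function $w$ on $\sigma$, with $0<w\le q^C$ and $\int_\sigma w\ge q^{-C}$, such that $\Lambda(f)=\int_{\sigma_i}wf$ satisfies
\[
|Q(u_f,u_{f'})+\Lambda(f)\Lambda(f')|\le e^{-cR/p}\|f\|\|f'\|
\]
for $f\in H^{1/2}(\sigma_i)$, $f'\in H^{1/2}(\sigma_j)$ and $i\ne j$.
\end{lemma}

\begin{proof}
By Green's formula, $B_{ij}(f,f'):=-Q(u_f,u_{f'})=\int_{\sigma_j}f'\,\partial_nu_f$, where $n$ is the normal pointing into $H$. On the $j$-th arm write $u_f=\bar u+u^\perp$, where $\bar u$ is the average over the deck group of that arm. Both terms solve $\Delta u+\lambda u=0$ and vanish on $\sigma_j$.

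The function $u^\perp$ has mean zero on every ring. By \eqref{e:poinc}, Lemma \ref{l:chain}(b) applies with $\kappa=Cp$. Thus $|\partial_nu^\perp|\le e^{-cR/p}\|f\|$ on $\sigma_j$. The function $\bar u$ descends to $W$, where Lemma \ref{l:chain}(c) applies with $\gamma'=\sigma$. Take $\psi$ as in that lemma and put $\Lambda_0(f')=\int_{\sigma_j}f'\partial_n\psi$. We have $0<\partial_n\psi\le q^C$. Since $\psi$ dominates its harmonic counterpart, $\Lambda_0(1)\ge q^{-C}$ by Lemma \ref{l:chain}(a). Therefore
\[
B_{ij}(f,f')=\kappa(f)\Lambda_0(f')+O(e^{-cR/p}\|f\|\|f'\|)
\]
for some number $\kappa(f)$. Taking $f'=1$ identifies $\kappa(f)$ with $B_{ij}(f,1)/\Lambda_0(1)$ up to a similar error. The same argument applies with $i$ and $j$ exchanged, and so
\[
B_{ij}(f,f')=\frac{B_{ij}(1,1)}{\Lambda_0(1)^2}\,\Lambda_0(f)\Lambda_0(f')+O(e^{-cR/p}\|f\|\|f'\|).
\]
By $2$-transitivity, $B=B_{ij}(1,1)$ does not depend on $i\ne j$. Clearly $B\le q^C$. By the maximum principle, $B$ is at least the flux through $\sigma_j$ of the harmonic function equal to $1$ on $\sigma_i$ and $0$ on the other $\sigma_k$. By symmetry this flux is the energy of that function divided by $p-1$, which is at least $q^{-C}$ by Lemma \ref{l:coercive}. Take $w=\sqrt B\,\partial_n\psi/\Lambda_0(1)$.
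\end{proof}

Put a state $s$ on the first arm. Its \emph{response} is
\begin{equation}\label{e:response}
r(s)=\max_u\big(2\Lambda(u)-Q(u)-\Lambda(u)^2\big)=\max_{u\neq0}\frac{\Lambda(u)^2}{Q(u)+\Lambda(u)^2}\in(0,1).
\end{equation}
Here $u$ ranges over admissible functions on $P_1$ vanishing on $\sigma_2,\dots,\sigma_p$, and $\Lambda(u)=\Lambda(u|_{\sigma_1})$. Any other arm gives the same number. Let $u_s$ attain the first maximum. We write
\[
s_+=(\emptyset,1),\qquad s_-=(\text{all holes},1),\qquad r_\pm=r(s_\pm).
\]

\begin{proposition}[Additivity]\label{p:add}
To each configuration with $\frac12\le\phi\le2$ one can attach a number $F(\s)$, depending continuously on the functions $\phi$, such that:
\begin{enumerate}[\upshape(a)]
\item $|F(\s)-\sum_ir(s_i)|\le\delta$, where $\delta=e^{-cR/p}$;
\item $\mu_2(\s)>\lambda$, and $\mu_1(\s)-\lambda$ is positive, zero or negative together with $1-F(\s)$;
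\item $|\mu_1(\s)-\lambda|\le q^C|F(\s)-1|$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $P$ put $\mathcal L(u)=\sum_i\Lambda(u|_{\sigma_i})$ and $Q^+=Q+\mathcal L^2$. The form $Q$ is coercive on functions vanishing on all $\sigma_i$, by Lemma \ref{l:coercive} and \eqref{e:path}. So every admissible function splits $Q$-orthogonally into such a function and the minimizing extension $u$ of its traces $f_i$ on the $\sigma_i$.

Let $e_i(f_i)$ be the minimum of $Q$ on $P_i$ with trace $f_i$ on $\sigma_i$ and $0$ on the other $\sigma_j$. Lemma \ref{l:coercive} gives $e_i(f_i)\ge q^{-C}\|f_i\|^2$. By Lemma \ref{l:cross},
\[
Q^+(u)=\sum_ie_i(f_i)+\sum_{i\ne j}Q(u_{f_i},u_{f_j})+\mathcal L(u)^2
=\big(1+O(e^{-cR/p})\big)\sum_i\big(e_i(f_i)+\Lambda(f_i)^2\big).
\]
Hence $Q^+$ is coercive on all admissible functions. Define $F(\s)=\max\mathcal L^2/Q^+$. If $Q^+$ is replaced by the last sum, this maximum is $\sum_ir(s_i)$ by \eqref{e:response}. This proves (a).

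Part (b) follows from $Q=Q^+-\mathcal L^2$ and the min-max principle. For (c), note that $\mu_1\le C$ and $Q^+(u)\le q^C\|u\|^2_{H^1}$. We have $Q\ge(1-F)Q^+$, with equality at a maximizer of $\mathcal L^2/Q^+$. Evaluating at the ground state bounds $\mu_1$ from below, and using the maximizer as a test function bounds it from above.
\end{proof}

\begin{lemma}[Properties of the response]\label{l:resp}
Let $s=(\D,\phi)$ be a state.
\begin{enumerate}[\upshape(a)]
\item The function $u_s$ is the same on all copies of $Z$, is positive in the interior, and solves $\Delta u+\lambda\phi u=0$ on $Z$. Moreover $\|u_s\|_{H^1}\le q^C$ and $\int_\sigma u_s\ge q^{-C}$.
\item The map $\phi\mapsto u_s$ extends holomorphically to complex $\phi$ with $|\phi|<5$. The first two derivatives of $r$ with respect to $\phi\in L^\infty$ are bounded by $q^C$, and the first is $\psi\mapsto\lambda(p-1)\int_Z\psi u_s^2$.
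\item $r(s)\le r_++q^C\|\phi-1\|_\infty$.
\item If $Z$ begins with a chain of $\ell$ cells on which $\phi=1$ and all holes lie in $\D$, then $|r(s)-r_-|\le q^Ce^{-c\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $u_s$ is characterized by
\begin{equation}\label{e:us}
Q(u_s,v)+\Lambda(u_s)\Lambda(v)=\Lambda(v)\quad\text{for all }v,
\end{equation}
and $r(s)=\Lambda(u_s)$. It is $G_0$-invariant by uniqueness. It is positive because $Q(u_s,\cdot)=(1-r(s))\Lambda$ is a positive functional and $Q$ is coercive. A test function equal to $1$ on $\sigma_1$ and supported near it gives $r(s)\ge q^{-C}$. This proves (a).

By Lemma \ref{l:coercive} and \eqref{e:lambda}, equation \eqref{e:us} remains coercive for complex $\phi$ with $|\phi|<5$, and its solution operator has norm at most $q^C$. This gives (b). Part (c) follows, since enlarging $\D$ decreases $r$.

For (d), Lemma \ref{l:chain}(b) with $\kappa=C$, together with \eqref{e:path}, shows that $u_s$ and $u_{s_-}$ have $H^1$ norm at most $q^Ce^{-c\ell}$ from the $\ell$-th cell onwards. Cut off either one in that cell and use it in \eqref{e:response} for the other state.
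\end{proof}

\subsection{Independence of squares of solutions}\label{s:indep}
In the rest of Section \ref{s:key}, $R=q^{d+23}$. Write $x=(x',x'')\in\F_q^{2d}\times\F_q^d$ for $x\in X$, and put $h=2dq$. We take for $Z$ the union of the following parts.
\begin{itemize}
\item The \emph{stem} is a chain of $q^{d+19}$ cells, starting at $\sigma$. Its exit is the \emph{root}.
\item At the root starts a complete binary tree of cells, in which the exit and side of a cell are glued to the entrances of its children. It ends in $q^d$ circles, indexed by $y\in\F_q^d$.
\item Each of these circles is followed by a \emph{gate}, a chain made of $d\log_2q$ blocks of $q$ cells.
\item Each gate is followed by a \emph{probe}. This is a chain of $q^4$ cells (the \emph{inlet}), followed by a chain of cells numbered $0,\dots,h$ (the \emph{comb}). The side of cell $i$ of the comb carries a chain of $q^4$ cells (the $i$-th \emph{branch}). The exit $E_i$ of that branch is a hole, called a \emph{mirror}.
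\end{itemize}
Thus $Z$ has fewer than $R$ cells.

Fix an integer $\ell$ with $q^{d+18}\le\ell<q^{d+19}$. We label the holes of $Z$ by affine maps $X\to\F_2$ as follows.
\begin{itemize}
\item The holes of the first $\ell$ cells of the stem, and the mirrors $E_0$, get the constant $1$.
\item The holes in the $k$-th block of the gate $y$ get the $k$-th coordinate of $x''-y$ in a fixed $\F_2$-basis of $\F_q^d$.
\item The mirrors $E_1,\dots,E_h$ of each probe get the maps $\Tr(\theta x_k)$, with $\theta\in\F_q$ and $k\le2d$.
\item All other holes get $0$.
\end{itemize}
Let $\D_x$ be the set of holes whose label equals $1$ at $x$. Put $\chi_i(x)=-1$ if $E_i\in\D_x$, and $\chi_i(x)=1$ otherwise. Every character of $x'\in\F_q^{2d}$ is a product of $2d$ of the signs $\chi_1,\dots,\chi_h$.

Fix a smooth $\zeta:Z\to[0,1]$ equal to $1$ beyond the root, and to $0$ on the stem outside a thin collar of the root. In the interior of the last cell of branch $0$, fix a holomorphic coordinate disc $\{|z|<100\}$, the same in every probe. Let $\beta\ge0$ be a fixed cutoff supported in these discs and equal to $1$ for $|z|\le10$.

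For complex $t$ with $|t|\le3$, let $u_{x,t}$ be the function $u_s$ for $s=(\D_x,1-t\zeta)$. Let $A_x$ be the maximum of $u_{x,1}$ on the root, and put
\[
v_{x,t}=u_{x,t}/A_x,\qquad T(t):\C^X\to L^2(Z),\quad T(t)\mathbf c=\beta\sum_x\mathbf c_xv_{x,t}^2 .
\]
The function $v_x:=v_{x,1}$ is harmonic beyond the root. By the maximum principle and Harnack's inequality, $0\le v_x\le C$ on the support of $\zeta$. Fix a point of $E_0$, and let $N_{x,y}\in(0,C]$ be the inward normal derivative of $v_x$ at that point in the probe $y$.

\begin{lemma}\label{l:sizes}
We have $A_x\ge e^{-C\ell}$. Moreover $N_{x,y}\ge q^{-C}$ if $x''=y$, and $N_{x,y}\le e^{-cq}$ otherwise.
\end{lemma}

\begin{proof}
The function $u_{x,1}$ is nonnegative and superharmonic on $Z$, and $\int_\sigma u_{x,1}\ge q^{-C}$. Since the Poisson kernel of the first cell is positive, $u_{x,1}\ge q^{-C}$ at a fixed interior point of that cell. Harnack's inequality loses $e^{-C\ell}$ along the first $\ell$ cells, and Lemma \ref{l:chain}(a) loses $q^{-C}$ along the rest of the stem.

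The tree has depth $d\log_2q$, so $v_x\ge q^{-C}$ at the entrance of every gate. If $x''=y$, all holes of the gate, the inlet and branch $0$ are Neumann, except $E_0$. Lemma \ref{l:chain}(a), Harnack's inequality and Hopf's lemma then give $N_{x,y}\ge q^{-C}$. If $x''\ne y$, the gate contains $q$ consecutive cells with Dirichlet holes, and Lemma \ref{l:chain}(b) gives $N_{x,y}\le e^{-cq}$.
\end{proof}

The next lemma is the core of the argument. Continuing a harmonic function through a mirror multiplies its coefficients by a sign, and each passage costs only a factor $c/q$ in the exponent.

\begin{lemma}[Continuation through mirrors]\label{l:mirror}
Fix a probe $y$. Let $\mathbf c\in\C^X$ with $|\mathbf c|_1\le1$, and put $v_{\mathbf c}=\sum\mathbf c_xv_x$. If $|\partial_zv_{\mathbf c}|\le\exp(-q^{d+15})$ for $|z|\le1$, then
\[
\Big|\sum_x\mathbf c_x\chi(x)N_{x,y}\Big|\le\exp(-q^{13})
\]
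for every product $\chi$ of $d$ of the signs $\chi_1,\dots,\chi_h$.
\end{lemma}

\begin{proof}
Prolong each branch by its mirror image in $E_i$, and call the result $\Omega$. The \emph{ends} of $\Omega$ are the entrance of the inlet and the far circles of the added chains. Let $\widehat\Omega$ be the double of $\Omega$ along its other boundary circles. By Schwarz reflection, $v_x$ extends to a harmonic function on $\widehat\Omega$ with $|\nabla v_x|\le C$. So $\partial v_{\mathbf c}$ is a bounded holomorphic $1$-form on $\widehat\Omega$.

Let $\|\mathbf c\|_i$ be the maximum of $|\partial v_{\mathbf c}|$ on the two copies of $E_i$ in $\widehat\Omega$. Up to a fixed factor, it is the maximum on $E_i$ of $|\partial_sv_{\mathbf c}\pm\sqrt{-1}\,\partial_nv_{\mathbf c}|$ over both signs, where $\partial_s$ is the tangential derivative. On $E_i$ we have $\partial_sv_x=0$ if $\chi_i(x)=-1$, and $\partial_nv_x=0$ otherwise. Therefore
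\begin{equation}\label{e:flip}
\|\chi_i\mathbf c\|_i=\|\mathbf c\|_i .
\end{equation}

\emph{Harmonic measure.} Cut $\Omega$ along $E_i$ and keep the part containing the comb. Let $\omega$ be harmonic there, equal to $1$ on $E_i$ and $0$ on the ends, with the Neumann condition elsewhere. We claim that $\omega\ge c/q$ on $E_j$ for $j\ne i$.

A test function that decreases linearly along branch $i$ shows that $\omega$ has energy at most $Cq^{-4}$. By \eqref{e:path} and elliptic estimates, $\omega$ stays within $\epsilon=Cq^{-3/2}$ of a constant $\bar\omega\in[0,1]$ on the comb. Let $\kappa$ be the flux in Lemma \ref{l:chain}(a) from entrance to exit of a chain of $q^4$ cells. For a prolonged branch, symmetry shows that the corresponding harmonic function equals $\frac12$ on the mirror and has flux $\kappa/2$. By the maximum principle, the flux of $\omega$ through $E_i$ is at least $\kappa(1-\bar\omega-\epsilon)$, while its flux through each of the $h+1$ ends is at most $\kappa(\bar\omega+\epsilon)$. Conservation of flux gives $\bar\omega+\epsilon\ge1/(h+2)$. On $E_j$ we thus have $\omega\ge(\bar\omega-\epsilon)/2\ge c/q$, as claimed.

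\emph{One step.} On the same domain, let $\tau$ solve $\Delta\tau=-1$, with $\tau=0$ on $E_i$ and the ends and the Neumann condition elsewhere. The domain has $n\le Cq^5$ cells. We have $\int|\nabla\tau|^2=\int\tau\le Cn\max\tau$, while \eqref{e:path} and elliptic estimates give $(\max\tau)^2\le Cn\int|\nabla\tau|^2+C$. Hence $\tau\le Cq^{10}$.

Extend $\omega$ and $\tau$ evenly to the double. The curvature is $-1$, so $\Delta\log|\partial v_{\mathbf c}|\ge-1$, and $\log|\partial v_{\mathbf c}|-\tau$ is subharmonic. If $\|\mathbf c\|_i\le e^{-k}$, the maximum principle gives $\log|\partial v_{\mathbf c}|\le\tau-k\omega+C$. Consequently, for all $j$ and all $\mathbf c$ with $|\mathbf c|_1\le1$,
\begin{equation}\label{e:step}
\|\mathbf c\|_i\le e^{-k}\ \text{ and }\ k\ge q^{13}\quad\Longrightarrow\quad\|\mathbf c\|_j\le e^{-ck/q}.
\end{equation}

\emph{Iteration.} The last cell of branch $0$ and its mirror image, doubled along their Neumann holes, form a fixed connected surface. Its interior contains the coordinate disc and both copies of $E_0$. The two-constants theorem on this surface gives $\|\mathbf c\|_0\le\exp(-cq^{d+15})$. Write $\chi=\chi_{i_1}\cdots\chi_{i_d}$. Pass from $E_0$ to $E_{i_1},\dots,E_{i_d}$ and back to $E_0$ by \eqref{e:step}, using \eqref{e:flip} at each $E_{i_k}$. After these $d+1$ steps, $\|\chi\mathbf c\|_0\le\exp(-cq^{14})$. All $v_x$ vanish on $E_0$, and the lemma follows.
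\end{proof}

\begin{lemma}\label{l:indep}
For $\mathbf c\in\R^X$ we have $\|T(1)\mathbf c\|\ge\exp(-q^{d+16})|\mathbf c|$.
\end{lemma}

\begin{proof}
Suppose that $|\mathbf c|_1=1$ and $\|T(1)\mathbf c\|\le\exp(-q^{d+16})$. Fix a probe $y$. On its coordinate disc write $v_x=f_x+\overline{f_x}$, where $f_x$ is holomorphic and $|f_x|\le C$ for $|z|\le50$. The function
\[
\Phi(z,z')=\sum_x\mathbf c_x\big(f_x(z)+\overline{f_x(\overline{z'})}\big)^2
\]
is holomorphic and bounded on the bidisc of radius $50$, and $\Phi(z,\bar z)=\sum\mathbf c_xv_x(z)^2$. The latter function has bounded gradient and is small in $L^2$, so it is at most $\exp(-cq^{d+16})$ in modulus for $|z|\le9$. Put $z=\xi+\sqrt{-1}\,\eta$ and $z'=\xi-\sqrt{-1}\,\eta$. Applying the two-constants theorem in $\xi$ and then in $\eta$, we get a bound of the same form for $\Phi$ on $|z|,|z'|\le2$. Cauchy's estimate for $\partial_z\partial_{z'}\Phi$ now gives
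\begin{equation}\label{e:offdiag}
\Big|\sum_x\mathbf c_x\,\partial_zv_x(z)\,\overline{\partial_zv_x(z')}\Big|\le\exp(-cq^{d+16})\qquad(|z|,|z'|\le1).
\end{equation}

Let $\chi$ be a product of $d$ signs. By homogeneity, Lemma \ref{l:mirror} bounds the linear form $\mathbf e\mapsto\sum\mathbf e_x\chi(x)N_{x,y}$ on $\C^X$ by
\[
\exp(-q^{13})\max\Big(|\mathbf e|_1,\ \exp(q^{d+15})\max_{|z|\le1}|\partial_zv_{\mathbf e}|\Big).
\]
By the Hahn--Banach theorem there is a complex measure $\nu_\chi$ on $\{|z|\le1\}$, of total variation at most $\exp(q^{d+15})$, such that
\[
\Big|\chi(x)N_{x,y}-\int\partial_zv_x\,d\nu_\chi\Big|\le\exp(-q^{13})\qquad\text{for all }x\in X.
\]
Let $\chi'$ be a second such product. Integrating \eqref{e:offdiag} against $\nu_\chi\otimes\overline{\nu_{\chi'}}$, we find
\[
\Big|\sum_x\mathbf c_x\,\chi(x)\chi'(x)N_{x,y}^2\Big|\le C\exp(-q^{13}).
\]
The products $\chi\chi'$ exhaust the characters of $\F_q^{2d}$. By Fourier inversion, for every $x'$,
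\[
\Big|\sum_{x''}\mathbf c_{(x',x'')}N_{(x',x''),y}^2\Big|\le C\exp(-q^{13}).
\]
Lemma \ref{l:sizes} then gives $|\mathbf c_{(x',y)}|\le q^Ce^{-cq}$. This holds for all $x'$ and $y$, contradicting $|\mathbf c|_1=1$.
\end{proof}

\subsection{Prescribing the responses}
The value $t=1$ corresponds to a vanishing conformal factor. To stay near the hyperbolic metric we need $t$ near $0$, and we get there by using logarithmically many values of $t$. Put $m_0=1+L\log_2q$.

\begin{lemma}\label{l:cartan}
There are $t_1,\dots,t_{m_0}\in[0,e^{-q}]$ such that $\max_m\|T(t_m)\mathbf c\|\ge\exp(-q^{d+18})|\mathbf c|$ for all $\mathbf c\in\R^X$.
\end{lemma}

\begin{proof}
The difference $v_{x,t}-v_x$ solves an equation of the form \eqref{e:us} with source $\lambda(1-t)\zeta v_x$, and this source is bounded. So $|v_{x,t}|\le q^C$ on the support of $\beta$. Thus $T(t)$ is holomorphic, with $\|T(t)\|\le q^C$ for $|t|\le3$, and it is real for real $t$.

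Let $U\subset\R^X$ be a subspace of dimension $k\ge1$. The logarithm of the product of the singular values of $T(t)|_U$ is subharmonic in $t$, being the logarithm of the norm of the $k$-th exterior power. It is at most $Ck\log q$, and by Lemma \ref{l:indep} it is at least $-kq^{d+16}$ at $t=1$. In the disc $|t|<3$ slit along $[0,e^{-q}]$, the slit has harmonic measure at least $c/q$ at the point $1$. So for some $t\in[0,e^{-q}]$ the logarithm is at least $-Ckq^{d+17}$. For this $t$, at most $k/2$ singular values are smaller than $\epsilon=\exp(-C'q^{d+17})$, where $C'$ is a large constant.

Start with $U_1=\R^X$. Choose $t_m$ in this way for $U_m$, and let $U_{m+1}\subset U_m$ be spanned by the singular vectors with singular value less than $\epsilon$. If $U_m=0$, take $t_m=0$. Since $\dim U_1=2^{m_0-1}$, we have $U_{m_0+1}=0$. Write $\mathbf c=\sum\mathbf c^{(m)}$ with $\mathbf c^{(m)}\in U_m\ominus U_{m+1}$. The vector $T(t_m)\mathbf c^{(m)}$ is orthogonal to $T(t_m)U_{m+1}$, so
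\[
\|T(t_m)\mathbf c\|\ge\epsilon|\mathbf c^{(m)}|-q^C\sum_{m'<m}|\mathbf c^{(m')}| .
\]
By induction, $|\mathbf c|\le(q^C/\epsilon)^{m_0}\max_m\|T(t_m)\mathbf c\|$, which suffices.
\end{proof}

For $\alpha\in\R^X$ with $|\alpha|\le e^{-q}$, define
\[
\phi_{m,\alpha}=1-t_m\zeta+\beta\,T(t_m)\alpha,\qquad \Psi(\alpha)=\Big(\sum_{m=1}^{m_0}r(\D_x,\phi_{m,\alpha})\Big)_{x\in X}.
\]

\begin{proposition}\label{p:control}
We have $|\Psi(0)_x-m_0r_-|\le e^{-c\ell}$ for all $x$. Moreover, there is a constant $C_1$ with the following property. For $\xi\in\R^X$ with $|\xi|_\infty\le e^{-C_1\ell}$, there is $\alpha(\xi)$, depending continuously on $\xi$, such that
\[
\Psi(\alpha(\xi))=\Psi(0)+\xi\qquad\text{and}\qquad\|\phi_{m,\alpha(\xi)}-1\|_{C^k}\le C_ke^{-q}\ \text{ for all }m,k .
\]
\end{proposition}

\begin{proof}
The first assertion is Lemma \ref{l:resp}(d). By Lemma \ref{l:resp}(b),
\[
d\Psi(0)=\lambda(p-1)\operatorname{diag}(A_x^2)\sum_mT(t_m)^*T(t_m).
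\]
By \eqref{e:lambda}, Lemmas \ref{l:sizes} and \ref{l:cartan}, and $\ell\ge q^{d+18}$, the inverse of this matrix has norm at most $e^{C\ell}$. The second derivative of $\Psi$ is bounded by $q^C$. The inverse function theorem therefore gives $\alpha(\xi)$ with $|\alpha(\xi)|\le e^{-\ell}$, if $C_1$ is large. Elliptic estimates bound the $C^k$ norm of $\beta T(t_m)\alpha$ by $C_kq^C|\alpha|$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Selection of the split polynomials and proof of Theorem \ref{t:approx}}\label{s:select}
Let $P$ be as in Section \ref{s:star}, and give the holes of $H$ the label $0$. Divide the arms into three kinds. On any one arm, all copies of $Z$ have the same labels and the same function $\phi$.
\begin{itemize}
\item For each of the forms \eqref{e:forms} there are $q$ \emph{counting arms}. On these, every hole of $Z$ is labelled by that form, and $\phi=1$.
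\item There are $n_c\le q^{3/2}$ \emph{control arms}, with arbitrary labels for now.
\item The remaining arms are \emph{idle}: all their labels are $0$. There is at least one, since $p\ge q^4$.
\end{itemize}
On the control and idle arms we allow any $\phi$ with $|\phi-1|\le Ce^{-q}$ that is constant near each hole and equal to $1$ near $\sigma$. The forms \eqref{e:forms} span $V^*$ because $L<q$, so Section \ref{s:reflect} produces a closed surface $M$. Its genus is
\begin{equation}\label{e:genus}
g\asymp q^Lp^2R .
\end{equation}
Let $\s(f)$ be the configuration that Lemma \ref{l:sectors} associates with $(f,0)$.

Fix a \emph{reference configuration} $\s^0$ in which $n_*=\frac{q^2}2(q-L)+n_c$ arms are in the state $s_-$ and the others in the state $s_+$. Define
\[
\lambda=\mu_1(\s^0).
\]
This number does not depend on the labels or on the functions $\phi$. By \eqref{e:poinc}, $\lambda\ge q^{-C}$. For an upper bound, take a test function that falls linearly from $1$ to $0$ along each of the $n_*$ arms, vanishes on their copies of $Z$, and equals $1$ elsewhere. It has energy at most $Cn_*p/R$ and squared norm at least $cp^2R$. Since $n_*\le q^3$, condition \eqref{e:lambda} holds. By Proposition \ref{p:add},
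\begin{equation}\label{e:ref}
F(\s^0)=1,\qquad\Big|\sum_ir(s_i^0)-1\Big|\le\delta .
\end{equation}

\begin{lemma}\label{l:select}
Apart from the simple eigenvalue $0$ and the eigenvalues $\mu_1(\s(x))$ with $x\in\mathcal S$, all eigenvalues of $(M,\phi\mathsf g_0)$ are larger than $\lambda$.
\end{lemma}

\begin{proof}
In the problems $(f,1)$ of Lemma \ref{l:sectors}, every hole of $H$ is Dirichlet. Applying \eqref{e:path} to the cover $P\to\Pi_0\cup W\cup Z$ shows that their eigenvalues are at least $c/R^2>\lambda$. In the problems $(f,0)$, Proposition \ref{p:add}(b) gives $\mu_2>\lambda$, and $\mu_1(\s(0))=0$. It remains to prove that $F(\s(f))<1$ when $f\ne0$ and $f\notin\mathcal S$.

The configuration $(s_+,\dots,s_+)$ has $\mu_1=0$, so for it $F\ge1+q^{-C}$ by Proposition \ref{p:add}(b),(c). Comparing with \eqref{e:ref} gives $r_+-r_-\ge q^{-C}$.

Now $f$ has at most $L-1$ distinct roots. So at least $\frac{q^2}2(q-L)+\frac{q^2}2$ counting arms are in the state $s_-$. By Lemma \ref{l:resp}(c), every other arm has response at most $r_++q^Ce^{-q}$. Hence
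\[
F(\s(f))\le1+2\delta-\Big(\frac{q^2}2-n_c\Big)(r_+-r_-)+q^Ce^{-q}<1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
Take $Z$ to be one cell, $R=q^{20}$, $n_c=0$ and $\phi=1$. For $x\in\mathcal S$, the configuration $\s(x)$ is a permutation of $\s^0$. By Proposition \ref{p:add} and \eqref{e:ref}, $|\mu_1(\s(x))-\lambda|\le q^C\delta$. Since $\lambda\ge q^{-C}$, Lemma \ref{l:select} shows that $M$ has at least $\binom q{3d}\ge cq^{3d}$ eigenvalues in $[\lambda_2(M),(1+e^{-q})\lambda_2(M)]$. By \eqref{e:genus}, $g\asymp q^{3d+28}$. Choose $d$ with $3d/(3d+28)>1-\varepsilon$.
\end{proof}

\subsection{Proof of Theorems \ref{t:precise} and \ref{t:main}}
Take $R=q^{d+23}$, the surface $Z$ of Section \ref{s:indep}, and $n_c=Lqm_0$. This determines $\lambda$. Put $\ell_j=C_2^{\,j}q^{d+18}$ for $1\le j\le L$, where the integer $C_2$ is a large constant. For $\ell=\ell_j$, denote the objects of Proposition \ref{p:control} by $\Psi_j$, $\alpha_j(\cdot)$ and $\phi^{j}_{m,\alpha}$.

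\medskip
\noindent\emph{The control arms.} We index them by $(j,\theta,m)$, with $1\le j\le L$, $\theta\in\F_q$ and $1\le m\le m_0$. Consider the affine maps
\[
\pi_{j,\theta}:X\to X,\qquad\pi_{j,\theta}(x)=(x_1,\dots,x_{j-1},x_j+\theta,0,\dots,0).
\]
The arm $(j,\theta,m)$ receives the labels of Section \ref{s:indep} for $\ell=\ell_j$, composed with $\pi_{j,\theta}$ and extended linearly to $V$. Its conformal factor is $\phi^j_{m,0}$ if $\theta\ne0$, and $\phi^j_{m,\alpha_j(\xi_j)}$ if $\theta=0$. The vectors $\xi_j\in\R^X$, with $|\xi_j|_\infty\le e^{-C_1\ell_j}$, are still to be chosen.

For $x\in X$, the responses of the control arms of level $j$ in $\s(x)$ add up to
\[
qm_0r_-+S_j(x)+\xi_j(\pi_{j,0}x),\qquad\text{where}\quad S_j(x)=\sum_{\theta\in\F_q}\big(\Psi_j(0)_{\pi_{j,\theta}x}-m_0r_-\big).
\]
Because of the sum over $\theta$, the function $S_j$ depends only on $x_1,\dots,x_{j-1}$. In particular $S_1$ is constant. Proposition \ref{p:control} gives $|S_j|\le qe^{-c\ell_j}$.

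\medskip
\noindent\emph{Cancelling the $S_j$.} If $C_2$ is large, then $|S_{j+1}|\le e^{-C_1\ell_j}$. For $j<L$ we may therefore take $\xi_j=-S_{j+1}$, and then $\xi_j(\pi_{j,0}x)=-S_{j+1}(x)$.

To cancel $S_1$, give one idle arm the conformal factor $1+\alpha_0\zeta$. The first part of the proof of Lemma \ref{l:sizes}, now with no Dirichlet holes, gives $u_{s_+}\ge q^{-C}$ near the root. By Lemma \ref{l:resp}(b), the response of this arm has derivative at least $q^{-C}$ at $\alpha_0=0$, and second derivative at most $q^C$. So it equals $r_+-S_1$ for some $\alpha_0$ with $|\alpha_0|\le q^C|S_1|\le e^{-q}$. The other idle arms keep $\phi=1$.

\medskip
\noindent\emph{Cancelling the remaining error.} For $x\in\mathcal S$, exactly $\frac{q^2}2(q-L)$ counting arms are in the state $s_-$. Also $\pi_{L,0}$ is the identity. So the responses in $\s(x)$ add up to $\sum_ir(s^0_i)+\xi_L(x)$. By Proposition \ref{p:add}(a) and \eqref{e:ref},
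\[
F(\s(x))=1+\xi_L(x)+e_x(\xi_L),\qquad|e_x(\xi_L)|\le2\delta,
\]
where $e_x$ is continuous. Since $R/p\ge q^{d+19}/2$ and $\ell_L\le Cq^{d+18}$, we have $2\delta\le e^{-C_1\ell_L}$.

Take $\xi_L$ supported on $\mathcal S$. The map $\xi_L\mapsto(-e_x(\xi_L))_{x\in\mathcal S}$ sends the cube $[-2\delta,2\delta]^{\mathcal S}$ continuously to itself. By Brouwer's theorem it has a fixed point. There $F(\s(x))=1$, and hence $\mu_1(\s(x))=\lambda$, for every $x\in\mathcal S$.

By Lemma \ref{l:select}, $\lambda_2(M,\phi\mathsf g_0)=\lambda$, with multiplicity $|\mathcal S|=\binom q{3d}$. The bounds on $\phi-1$ follow from Proposition \ref{p:control} and $|\alpha_0|\le e^{-q}$. Finally $g\asymp q^{4d+31}$ by \eqref{e:genus}. This proves Theorem \ref{t:precise}.\qed

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose $\kappa\in(b,a)$, and $d$ with $3d/(4d+31)>3/4-\varepsilon$. Apply Theorem \ref{t:precise} with $2\rho\sqrt{|\kappa|}$ in place of $\rho$. The curvature of $|\kappa|^{-1}\phi\mathsf g_0$ is $\kappa+O(e^{-q})$, which lies in $[b,a]$ for large $q$. In negative curvature the injectivity radius is half the length of a shortest noncontractible loop, so it is at least $\rho$. Scaling does not change multiplicities, and $\binom q{3d}\ge g^{3/4-\varepsilon}$ for large $q$.
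\end{proof}

\begin{remark}
The exponent comes from the following balance, in which fixed powers of $q$ are ignored. Arms of length $R$ leave an error $e^{-R}$. At that precision one probe separates $R^2$ sign patterns, because the two variables in \eqref{e:offdiag} are continued independently. There is room for $R$ probes. We can thus equalize $R^3$ eigenvalues, on a surface made of $R^3$ copies of a piece of area $R$. We do not know whether $3/4$ can be increased.
\end{remark}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l:cell}]
Take a simple closed geodesic on a closed oriented hyperbolic surface. We use Scott's theorem \cite{Scott}: every compact subset of the cover associated with a finitely generated subgroup of a surface group embeds in an intermediate finite cover. Applied to the cyclic group of the geodesic, it gives a finite cover in which a lift $\gamma$ has an embedded collar of width $\rho$ on each side. By residual finiteness, there is a further regular finite cover with injectivity radius at least $\rho$. In it, the components of the preimage of $\gamma$ have equal lengths and disjoint embedded collars of width $\rho$. Cut along them and keep one component. If it has fewer than three boundary circles, it has positive genus. In that case replace it by a connected triple cover to which the boundary circles lift.
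\end{proof}

\begin{proof}[Proof of Lemma \ref{l:chain}]
(a) Let $\psi_0$ be the harmonic function in the statement. Its flux equals its energy, which is at least $c/n$ by \eqref{e:path} and the trace inequality. The flux is also at most $C\max_{\gamma_n}\psi_0$, by the maximum principle and the boundary gradient estimate. Harnack's inequality gives $\psi_0\ge c/n$ on $\gamma_n$. Finally $u\ge(\min_{\gamma_1}u)\psi_0$ by the maximum principle.

(b) Put $\mathcal E_k=\int_{Y_k}|\nabla u|^2$. Multiply the equation by $\chi u$, where $\chi$ rises from $0$ to $1$ over the $k$-th cell and equals $1$ on $Y_{k+1}$. This gives
\[
\mathcal E_{k+1}\le\tfrac12\mathcal E_k+C\kappa(\mathcal E_k-\mathcal E_{k+1}),
\]
so $\mathcal E_{k+1}\le(1-c/\kappa)\mathcal E_k$.

(c) By \eqref{e:path}, the form $\int|\nabla u|^2-\lambda u^2$ is coercive on functions vanishing on $\gamma'$, on every final segment of the chain. The comparison principle therefore holds on these segments. In particular $\psi\ge\psi_0$, and $\psi\ge c$ on $\gamma_2$. Let $m_k$ and $M_k$ be the minimum and maximum of $u/\psi$ on $\gamma_k$. Beyond $\gamma_k$, the solutions $u-m_k\psi$ and $M_k\psi-u$ are nonnegative, and their sum is $(M_k-m_k)\psi$. By Harnack's inequality, one of them is at least $c(M_k-m_k)\psi$ on all of $\gamma_{k+1}$. Thus $M_{k+1}-m_{k+1}\le(1-c)(M_k-m_k)$. Iterate from $k=2$ and take $\kappa=m_n$.
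\end{proof}

\end{document}
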